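# The exact size of the defect in the collision of nearly equal gKdV solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two stable solitons of $u_t+(u_{xx}+f(u))_x=0$ with incoming speeds $c(1\pm h)$, $h\ll1$. We prove that the residue left by their collision has $L^2$ norm
$$\tfrac{2}{\sqrt{15}}\,c^{1/4}|\Delta(c)|\,h^{5/2}|\ln h|+O(h^{5/2}),\qquad \Delta(c)=f''(0)\,\partial_c\!\int Q_c^2-6c\,\partial_c\!\int Q_c .$$
For $f(u)=u^4$ this closes the gap between the upper and lower bounds of Martel and Merle, which they posed as an open problem. We also show that $\Delta$ vanishes identically only for the KdV, mKdV and Gardner nonlinearities. For every other analytic $f$, collisions of nearly equal stable solitons are therefore inelastic, except possibly at isolated values of $c$. The solitons need not be small.

## 1. Introduction

Consider
$$u_t+(u_{xx}+f(u))_x=0,\qquad f\in C^\infty(\mathbb R),\quad f(u)=u^n+O(u^{n+1}),\quad n\in\{2,3,4\}.\tag{1.1}$$
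Let $F(u)=\int_0^uf$. The equation is locally well posed in $H^1$ [KPV]. It conserves the mass $\int u^2$ and the energy $E(u)=\int(\frac12u_x^2-F(u))$.

Solitons are the solutions $Q_c(x-ct)$, where $Q_c\in H^1$ is even and positive and $Q_c''+f(Q_c)=cQ_c$. Let $(0,c_*)$ be the largest interval of this form on which $Q_c$ exists. Put
$$I(c)=\int Q_c,\qquad M(c)=\int Q_c^2,\qquad \Delta(c)=f''(0)M'(c)-6cI'(c).$$

Fix $c\in(0,c_*)$ satisfying the stability condition $M'(c)>0$. For small $h>0$ and any $x_1^-,x_2^-$, there is a unique $H^1$ solution such that
$$\lim_{t\to-\infty}\big\|u(t)-Q_{c(1-h)}(\cdot-c(1-h)t-x_1^-)-Q_{c(1+h)}(\cdot-c(1+h)t-x_2^-)\big\|_{H^1}=0.\tag{1.2}$$
This is due to Martel [Ma]; see [MM2, §1] for the statement with general $f$. The collision is *elastic* if $u(t)$ is also asymptotic in $H^1$ to a sum of two solitons as $t\to+\infty$. This happens in the integrable cases $f=u^2+\beta u^3$ and $f=u^3$.

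### Previous results

Mizumachi [Mi] proved for $f=u^3,u^4$ that nearly equal solitons repel each other. For $f=u^4$ and $c=1$, Martel and Merle [MM4, Theorem 1] proved that the collision is inelastic. If $w$ is the residue and $c_1^+$ is the larger outgoing speed, their bounds are
$$h^3\lesssim\liminf_{t\to+\infty}\|w(t)\|_{H^1}\lesssim h^2|\ln h|^{1/2},\qquad h^5\lesssim c_1^+-(1+h)\lesssim h^4|\ln h|^{2\sigma},$$
for some unspecified $\sigma$. Through the conservation laws, the last upper bound corresponds to a residue $O(h^{5/2}|\ln h|^\sigma)$. They write: "there is a gap between the lower and the upper bounds for the size of the defect. It is an open problem" [MM4, §1.2].

For $f=u^4$, inelasticity is also known when the ratio of the speeds is small [MM3] or lies in $(3/4,1)$ [MM5]. Neither paper determines the size of the defect.

For general $f$, Martel and Merle [MM2, Remark 1] asked when collisions are inelastic and how large the defect is. Muñoz [Mu] proved inelasticity when $f^{(k)}(0)\ne0$ for some $k\geq 4$, for two small solitons of very different sizes, $c_2\ll c_1\ll1$. For recent work on nearly equal solitary waves in higher dimensions, see [PV].

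### New results

**Theorem 1.** *Let $c\in(0,c_*)$ with $M'(c)>0$, and let $h>0$ be small. The solution (1.2) is global. There are $c_1^+>c_2^+$ and $x_1^+,x_2^+$ such that*
$$w^+(t)=u(t)-\sum_{j=1,2}Q_{c_j^+}(\cdot-c_j^+t-x_j^+)$$
*tends to $0$ in $H^1(x>c(1-4h)t)$ as $t\to+\infty$. Moreover,*
$$\lim_{t\to+\infty}\|w^+(t)\|_{L^2}=\frac{2c^{1/4}}{\sqrt{15}}|\Delta(c)|\,h^{5/2}|\ln h|+O(h^{5/2}),\qquad \limsup_{t\to+\infty}\|\partial_xw^+(t)\|_{L^2}=O(h^3).\tag{1.3}$$
*Both $c_1^+-c(1+h)$ and $c(1-h)-c_2^+$ are equal to*
$$\frac{2\sqrt c\,\Delta(c)^2}{15M'(c)}\,h^4|\ln h|^2+O(h^4|\ln h|).\tag{1.4}$$
*The constants depend only on $f$ and $c$.*

For $f=u^4$ we have $I(c)=c^{-1/6}I(1)$ and $M(c)=c^{1/6}M(1)$. This gives the answer to the problem in [MM4].

**Corollary.** *For $f=u^4$, $c=1$ and $Q=Q_1$, as $h\to0$,*
$$\lim_{t\to+\infty}\|w^+(t)\|_{L^2}\sim\frac{2\int Q}{\sqrt{15}}\,h^{5/2}|\ln h|,\qquad c_1^+-(1+h)\sim\frac{4(\int Q)^2}{5\int Q^2}\,h^4|\ln h|^2 .$$
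*The first equivalent also holds for the $\liminf$ and the $\limsup$ of the $H^1$ norm.*

**Theorem 2.** *Let $0<c_0<c_*$. Then $\Delta\equiv0$ on $(0,c_0)$ if and only if $f$ is a polynomial of degree at most $3$ on $[0,Q_{c_0}(0)]$.*

*If $f$ is real analytic and is not such a polynomial, the zeros of $\Delta$ in $(0,c_*)$ are isolated. For every other $c$ with $M'(c)>0$, the collision (1.2) is inelastic for all sufficiently small $h$.*

To my knowledge, (1.3) is the first asymptotic formula proved for the defect of a nonintegrable gKdV collision. We do not decide elasticity at the isolated zeros of $\Delta$, and we do not treat the regime $c_2\ll c_1$.

### Method

The main idea comes from Holmer's study [H] of a KdV soliton in a slowly varying potential. There the error is a long, low shelf, which is much smaller near the soliton than its global norm suggests. Holmer therefore estimates it separately in a local norm, combining a Martel–Merle virial identity with the energy method, and uses only the local norm in the modulation equations.

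Here each soliton is slowly forced by the other, and the shelf has height $h^3|\ln h|$ and length $h^{-1}$. We prove a local estimate whose error is smaller than this height. Globally we need only the crude bound $O(h^{1/2})$. We then compute the defect as the flux of mass across a curve just behind the solitons, so we never have to follow the radiation afterwards.

Our local norm uses the exponential weight of Pego and Weinstein [PW], which was applied to two solitons in [Mi]. The virial and energy identities give decay in this norm (Lemma 3). The approximate solution in §3 adapts to general $f$ the ansatz of [MM4], where the nondecaying tail was first noticed for $f=u^4$.

## 2. Preliminaries

The substitution $u(t,x)=\tilde u(c^{3/2}t,c^{1/2}x)$ replaces $f$ by $f/c$ and $c$ by $1$. It gives
$$\tilde\Delta(1)=\sqrt c\,\Delta(c),\qquad \tilde M'(1)=c^{3/2}M'(c),\qquad \|w\|_{L^2}=c^{-1/4}\|\tilde w\|_{L^2}.$$
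The size of the leading coefficient of $f$ plays no role below. So it suffices to prove Theorem 1 for $c=1$. We work with $U(t,x)=u(t,x+t)$, which solves
$$U_t+(U_{xx}-U+f(U))_x=0.$$

Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and product. Until §7, the symbols $I',M',\Delta$ denote values at $c=1$. Set
$$Q=Q_1,\quad \Lambda=\partial_cQ_c|_{c=1},\quad Z(x)=\int_{-\infty}^x\Lambda,\quad q=f'(Q),\quad L=-\partial_x^2+1-q,\quad b=f''(0).$$
Then $LQ'=0$, $L\Lambda=-Q$, and
$$\langle\Lambda,Q\rangle=\langle-Q',Z\rangle=M'/2,\qquad\langle Q',Q\rangle=0.\tag{2.1}$$

Let $\mathcal Y$ be the space of smooth functions each of whose derivatives is $O((1+|x|)^Ne^{-|x|})$ for some $N$. We use three known facts.

**(F1)** $\ker L=\operatorname{span}Q'$. If $G\in\mathcal Y$ and $G\perp Q'$, then $LA=G$ has a unique solution $A\in\mathcal Y$ with $A\perp Q'$. (This is the Fredholm alternative together with variation of constants.)

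**(F2)** Since $M'>0$, we have $\langle Lz,z\rangle\ge0$ for $z\in H^1$ with $z\perp Q$. Equality holds only for multiples of $Q'$ [W].

**(F3)** The function $\varphi=-Q'/Q$ is bounded, $\varphi'>0$, and for smooth, exponentially decaying real $v$ the virial identity
$$-\langle Lv',\varphi v\rangle=\tfrac32\int\big((v/Q)'\big)^2Q^2\varphi'$$
holds [MM1, Claim 2.2 and Lemma 3.2].

We also need the form of the soliton tails. Let $g(u)=2F(u)/u^2$. Integrating $(Q_c')^2=Q_c^2(c-g(Q_c))$ gives, for large $|x|$,
$$Q_c\exp\int_0^{Q_c}\big[(1-g(u)/c)^{-1/2}-1\big]\frac{du}u=\kappa(c)e^{-\sqrt c|x|},$$
with $\kappa(c)>0$ smooth. By inversion,
$$Q_c(x)=\Phi_c\big(\kappa(c)e^{-\sqrt c|x|}\big),\qquad\Phi_c(r)=r+O(r^2),\tag{2.2}$$
where $\Phi$ is smooth in $(c,r)$ up to $r=0$. Write $\kappa=\kappa(1)$. From $f(Q)=Q-Q''$ we get $\int f(Q)e^{\pm x}=2\kappa$.

Finally, we use Kato's identities [K]. For a weight $\chi=\chi(x-\xi(t))$ and $e(U)=\frac12U_x^2-F(U)$,
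$$\frac d{dt}\int U^2\chi=\int\big[-3U_x^2-(1+\dot\xi)U^2+2Uf(U)-2F(U)\big]\chi'+\int U^2\chi''',\tag{2.3}$$
$$\frac d{dt}\int e(U)\chi=\int\big[-\tfrac12(U_{xx}+f(U))^2-U_{xx}^2+f'(U)U_x^2-(1+\dot\xi)e(U)\big]\chi'+\tfrac12\int U_x^2\chi'''.\tag{2.4}$$
For $H^1$ solutions they hold in integrated form, by regularization and local smoothing.

### Linear decay

Fix $a=1/20$ for the rest of the paper. Put $D=\partial_x-a$ and
$$\mathcal A_0=-D^3+D,\qquad\mathcal A=e^{ax}\partial_xLe^{-ax}=\mathcal A_0-D(q\,\cdot).$$
The symbol of $\mathcal A_0$ has real part $-a(1-a^2+3k^2)$. Hence $T_0(t)=e^{t\mathcal A_0}$ satisfies, on $L^2$,
$$\|T_0(t)\|\le e^{-a(1-a^2)t},\qquad\|T_0(t)D\|\lesssim t^{-1/2}.\tag{2.5}$$
Consequently $\mathcal A$, with domain $H^3$, generates a semigroup
$$T(t)=T_0(t)+K(t),\qquad K(t)=-\int_0^tT_0(t-t')D\,qT(t')\,dt'.$$
The operator $K(t)$ is compact. Indeed, the integral over $[0,t-\delta]$ is Hilbert–Schmidt, and the rest has norm $O(\delta^{1/2})$.

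**Lemma 3.** *There is $\gamma>0$ such that, for $\phi\in L^2$ and $t\geq 0$,*
$$\|T(t)\phi\|\lesssim e^{-\gamma t}\|\phi\|+(1+t)\big(|\langle\phi,e^{-ax}Q\rangle|+|\langle\phi,e^{-ax}Z\rangle|\big).$$

*Proof.* Let $\mathcal X_0=e^{ax}\operatorname{span}\{Q',\Lambda\}$ and $\mathcal X_1=\{e^{-ax}Q,e^{-ax}Z\}^\perp$. Both spaces are invariant, because $LQ'=0$ and $LZ'=L\Lambda=-Q$. By (2.1), $L^2=\mathcal X_0\oplus\mathcal X_1$. On $\mathcal X_0$ the semigroup grows at most linearly.

On $\mathcal X_1$ the semigroup is quasi-compact, by (2.5) and the compactness of $K(t)$. A quasi-compact semigroup decays exponentially if its generator has no eigenvalue with $\operatorname{Re}\lambda\ge0$ [EN, Theorem V.3.7]. So suppose that
$$(Lz)'=\lambda z,\qquad\operatorname{Re}\lambda\ge0,\qquad e^{ax}z\in H^3\cap\mathcal X_1.$$
It suffices to show that $z\in\operatorname{span}\{Q',\Lambda\}$. Put $v=Lz$.

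Since $q$ decays exponentially, the behavior of $z$ at $\pm\infty$ is governed by the roots of $\omega-\omega^3=\lambda$. For $\omega=r+ik$ we have $\operatorname{Re}(\omega-\omega^3)=r(1-r^2+3k^2)$. So no root has $-1<r<0$. It follows that $z$ and its derivatives decay exponentially at $+\infty$, and that only roots with $r\ge0$ contribute at $-\infty$.

*Case $\operatorname{Re}\lambda>0$.* No root is purely imaginary, so $z$ also decays at $-\infty$. Then $0=\operatorname{Re}\langle v',v\rangle=\operatorname{Re}\lambda\,\langle z,Lz\rangle$. Since $z\perp Q$, (F2) shows that $z$ is a multiple of $Q'$.

*Case $\lambda=i(k+k^3)$ with $k\in\mathbb R$.* The only imaginary root is $ik$, and it is simple. So at $-\infty$ we have $z=\beta e^{ikx}$ up to exponentially small terms. The equation $v'=\lambda z$ shows that
$$\tfrac12|v|^2-(k+k^3)\operatorname{Im}(z\bar z')$$
is constant. Its limit is $0$ at $+\infty$ and $\frac12(1+k^2)(1+3k^2)|\beta|^2$ at $-\infty$. Hence $\beta=0$, and $v$ decays exponentially.

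Now $\lambda v=Lv'$ gives $\operatorname{Re}\langle Lv',\varphi v\rangle=0$. Applying (F3) to the real and imaginary parts shows that $v$ is a multiple of $Q$. Therefore $z\in\operatorname{span}\{Q',\Lambda\}$. ∎

## 3. The approximate solution and its shelf

Let $\Gamma=(\Gamma_1,\Gamma_2)$, where $\Gamma_j=(\mu_j,y_j)$. Write
$$y=y_1-y_2,\qquad\nu=\mu_1-\mu_2,\qquad x_j=x-y_j,\qquad R_j=Q_{1+\mu_j}(x_j).$$
Thus $x_2=x_1+y$. In this section $y$ is large and $|\mu|=|\mu_1|+|\mu_2|$ is small compared with $a$.

Define $\|r\|_a=\|e^{ax_1}r\|$. Call $r(x;\Gamma)$ *negligible* if, for every $k\geq 0$,
$$\|\partial_x^kr\|_a\lesssim_k(|\mu|^2+e^{-y})e^{-(1-a)y}.$$
We write $\simeq$ for equality up to negligible terms. The factor $e^{ay}$ absorbs powers of $y$ and factors $e^{C|\mu|y}$. Set
$$\alpha=4\kappa^2/M',\qquad\alpha_1=\alpha,\qquad\alpha_2=-\alpha.$$

**Proposition 4.** *There are smooth functions $W(x;\Gamma)$, $s(\Gamma)$ and $X_j(\Gamma)=\alpha_je^{-y}+O(|\mu|ye^{-y})$ with the following properties. With $V=R_1+R_2+W$, the residual*
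$$S=\sum_j(\mu_j\partial_{y_j}+X_j\partial_{\mu_j})V+(V_{xx}-V+f(V))_x$$
*is negligible. For every $k\geq 0$,*
$$|\partial_x^kW|+|\partial_x^k\nabla_\Gamma W|\lesssim y^2e^{-y}\min(1,e^{-x_1/2}),\tag{3.1}$$
$$|\partial_x^k(W-s)|\lesssim y^2e^{-y}e^{-|x_2|/2}\quad\text{for }x\le y_2.\tag{3.2}$$
*The height of the shelf is*
$$s=\tfrac14\Delta\,\alpha\,\nu\,y\,e^{-y}+O(|\mu|e^{-y}).\tag{3.3}$$

*Proof.* **Step 1: a solvability statement.** Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\mathcal G$ be the space of functions $G$ such that $G-\chi P_G\in\mathcal Y$ for some affine function $P_G$. For example, $J(x)=\int_x^\infty\Lambda$ belongs to $\mathcal G$, with $P_J=I'$ and $\langle J,Q'\rangle=M'/2$.

For $G\in\mathcal G$ there is $A\in\mathcal G$, depending linearly on $G$, such that
$$LA=G-\beta J,\qquad\beta=2\langle G,Q'\rangle/M',\qquad P_A=P_G-\beta I'.\tag{3.4}$$
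Indeed, $G-\beta J-L(\chi(P_G-\beta I'))$ lies in $\mathcal Y$ and is orthogonal to $Q'$, so (F1) applies.

**Step 2: the interaction term.** Let $k_j=\sqrt{1+\mu_j}$, and denote the inner tails of the solitons by
$$r_1=\kappa(1+\mu_1)e^{k_1x_1},\qquad r_2=\kappa(1+\mu_2)e^{-k_2x_2},$$
where $\kappa(\cdot)$ is the function in (2.2). We claim that
$$\mathcal I:=f(R_1+R_2)-f(R_1)-f(R_2)\simeq f'(R_1)r_2+\big(f'(R_2)-br_2\big)r_1.\tag{3.5}$$

On $[y_2,y_1]$, (2.2) shows that the difference of the two sides is a smooth function of $(r_1,r_2)$. It vanishes to second order on both axes, so it is $O(r_1^2r_2^2)=O(e^{-2(1-|\mu|)y})$. For $x\ge y_1$ the difference is $O(r_2^2(1+r_1))=O(e^{-2(1-|\mu|)y}e^{-x_1/2})$. The region $x\le y_2$ is symmetric. The same bounds hold for $x$-derivatives, and (3.5) follows.

Write the first term on the right of (3.5) in the variable $x_1$ and the second in the variable $x_2$. They carry the factors $e^{-k_2y}$ and $e^{-k_1y}$ respectively. Taylor expansion to first order in $\mu$ gives
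$$\mathcal I\simeq e^{-y}\sum_j(G_j+H_j)(x_j),$$
where
$$G_1=\kappa qe^{-x},\quad G_2=\kappa qe^x-b\kappa^2,\quad H_1=-\tfrac12\mu_2yG_1+\tilde H_1,\quad H_2=-\tfrac12\mu_1yG_2+\tilde H_2.$$
The functions $\tilde H_j$ are linear in $\mu$ and independent of $y$.

By (2.2), all these functions lie in $\mathcal G$. Their affine parts are the Taylor terms of $e^ybr_1r_2$ for $j=1$, and of $-e^ybr_1r_2$ for $j=2$. Hence
$$P_{G_1}=-P_{G_2}=b\kappa^2,\qquad P_{H_1}(x_1)+P_{H_2}(x_2)=0.\tag{3.6}$$
Since $qQ'=(f(Q))'$ and $\int f(Q)e^{\pm x}=2\kappa$, we also have
$$\langle G_1,Q'\rangle=2\kappa^2,\qquad\langle G_2,Q'\rangle=-2\kappa^2,\qquad\langle q,Q'\rangle=0.\tag{3.7}$$

**Step 3: the profiles.** By (3.4) and (3.7), we can solve
$$LA_1=G_1-\alpha_1J,\qquad P_{A_1}=\vartheta:=b\kappa^2-\alpha I',$$
$$LA_2=G_2+\vartheta q-\alpha_2J,\qquad P_{A_2}=-\vartheta.$$
Define the following elements of $\mathcal G$:
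$$\hat A_j(x)=\int_x^\infty A_j,\qquad\tilde q=f''(Q)\Lambda,\qquad\tilde J(x)=\int_x^\infty\partial_c^2Q_c|_{c=1}.$$
Using (3.4) again, solve first for $(B_1,\beta_1)$ and then for $(B_2,\beta_2)$:
$$LB_1=H_1+\nu\hat A_1+\mu_1\big(\tilde qA_1-A_1-\alpha_1\tilde J\big)-\beta_1J,$$
$$LB_2=H_2+\nu\hat A_2+\mu_2\big(\tilde q(A_2+\vartheta)-A_2-\alpha_2\tilde J\big)+qP_{B_1}(\cdot-y)-\beta_2J.$$

Both $B_j$ and $\beta_j$ are linear in $\mu$ and affine in $y$. The slope of $P_{B_1}$ does not depend on $y$. So the $y$-dependent part of $qP_{B_1}(\cdot-y)$ is a multiple of $q$, and by (3.7) it does not contribute to $\beta_2$. Therefore
$$\beta_1=-\tfrac12\alpha\mu_2y+O(|\mu|),\qquad\beta_2=\tfrac12\alpha\mu_1y+O(|\mu|).\tag{3.8}$$
Define
$$W=e^{-y}\sum_j(A_j+B_j)(x_j),\qquad X_j=e^{-y}(\alpha_j+\beta_j).$$

**Step 4: the shelf.** The affine parts of $A_1$ and $A_2$ cancel. Also,
$$P_{\hat A_1}(x_1)+P_{\hat A_2}(x_2)=-\vartheta x_1+\vartheta x_2+\text{const}=\vartheta y+\text{const}.$$
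Together with (3.6) and (3.8), this shows that $P_{B_1}(x_1)+P_{B_2}(x_2)$ does not depend on $x$. Call its value $e^ys$. Then
$$e^ys=\nu\vartheta y-(\beta_1+\beta_2)I'+O(|\mu|)=\nu y\big(b\kappa^2-\tfrac32\alpha I'\big)+O(|\mu|).$$
Since $\kappa^2=\alpha M'/4$, this is (3.3). The bounds (3.1) and (3.2) follow from this cancellation and the definition of $\mathcal G$.

**Step 5: the residual.** Let $\mathcal D=\sum_j(\mu_j\partial_{y_j}+X_j\partial_{\mu_j})$. The soliton equation gives
$$S=\sum_jX_j\partial_{\mu_j}R_j+\mathcal DW+\partial_x\big[W_{xx}-W+f(V)-f(R_1+R_2)+\mathcal I\big].$$
By (3.1), $f(V)-f(R_1+R_2)\simeq(f'(R_1)+f'(R_2))W$. Dropping terms that are quadratic in $\mu$ or contain a second factor $e^{-y}$, we find
$$\begin{aligned}
X_j\partial_{\mu_j}R_j&\simeq-e^{-y}\partial_x\big[(\alpha_j+\beta_j)J+\alpha_j\mu_j\tilde J\big](x_j),\\
\mathcal DW&\simeq e^{-y}\partial_x\sum_j\big[\nu\hat A_j-\mu_jA_j\big](x_j),\\
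f'(R_1)W&\simeq e^{-y}\big[(q+\mu_1\tilde q)A_1+qB_1\big](x_1),\\
f'(R_2)W&\simeq e^{-y}\big[(q+\mu_2\tilde q)(A_2+\vartheta)+qB_2+qP_{B_1}(\cdot-y)\big](x_2).
\end{aligned}$$
The last two lines use that, for $G\in\mathcal G$, the products $f'(R_1)G(x_2)$ and $f'(R_2)(G-P_G)(x_1)$ are $O(e^{-(1-a/2)y})$ in $\|\cdot\|_a$, together with their derivatives.

Substituting these expressions into $S$, all terms cancel by the four equations of Step 3. ∎

*Remark.* For KdV our formula gives $\alpha=16$, which reproduces the exact two-soliton phase shift. For $f=u^4$ it gives $\alpha=24\cdot10^{2/3}/\int Q^2$, twice the value printed in the arXiv version of [MM4]. We use no estimate from that paper.

## 4. The local estimate

Let $\eta>0$ be small; it is fixed below, independently of $h$. Choose $Z_\eta\in C_c^\infty$ with $\|e^{-ax}(Z-Z_\eta)\|_{H^3}\le\eta$.

Suppose $U(t)$ is close in $H^1$ to a sum of two distant solitons with speeds near $1$. By (2.1), (3.1) and the implicit function theorem, there are $C^1$ parameters $\Gamma(t)$ such that
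$$\varepsilon=U-V(\cdot;\Gamma),\qquad\langle\varepsilon,Q(x_j)\rangle=\langle\varepsilon,Z_\eta(x_j)\rangle=0,\quad j=1,2.\tag{4.1}$$
The function $\varepsilon$ is bounded but need not be in $L^2$. However, $w:=U-R_1-R_2=W+\varepsilon$ is in $H^1$.

By (1.2), as $t\to-\infty$,
$$(\mu_1,\mu_2)\to(-h,h),\qquad y\to\infty,\qquad\|w\|_{H^1}\to0.$$
So on some interval $(-\infty,t_*]$ the decomposition exists and satisfies
$$|\mu_j|\le2h,\qquad\big|\tfrac14\nu^2+\alpha e^{-y}-h^2\big|\le\tfrac12h^2,\qquad\|w\|_{H^1}\le h^{1/4}.\tag{B}$$
In particular $e^{-y}\lesssim h^2$. Put
$$m_j=(\dot\mu_j-X_j,\ \dot y_j-\mu_j),\qquad N(t)=\|\varepsilon(t)\|_a,\qquad\rho(t)=h^2e^{-(1-a)y(t)}.$$
Proposition 4 gives $\|S\|_a\lesssim\rho$.

**Proposition 5.** *Let $\eta$ and then $h$ be small enough, and assume (B) on $(-\infty,t_*]$. Then for $t\le t_*$, with constants independent of $h$ and $t_*$,*
$$\|e^{ax_1}\varepsilon(t)\|_{H^1}^2+\int_{t-1}^t\|e^{ax_1}\varepsilon\|_{H^2}^2\,dt'\lesssim\rho(t)^2,\qquad|m_1|+|m_2|\lesssim e^{ay}\rho.\tag{4.2}$$

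*Proof.* Here $o(1)$ denotes a quantity that tends to $0$ as $h\to0$, uniformly in time, when $\eta$ and the time step $\tau$ below are fixed. The equation for $\varepsilon$ is
$$\varepsilon_t+(\varepsilon_{xx}-\varepsilon+p\varepsilon)_x=-S-\sum_km_k\cdot\nabla_{\Gamma_k}V,\qquad p=\int_0^1f'(V+\theta\varepsilon)\,d\theta.\tag{4.3}$$
By (B) and (3.1), $\|\varepsilon\|_{L^\infty}\lesssim h^{1/4}$ and $p=q(x_1)+q(x_2)+o(1)$ in $L^\infty$.

Differentiating (4.1) gives, for $\zeta\in\{Q,Z_\eta\}$ and $j=1,2$,
$$\sum_k\langle m_k\cdot\nabla_{\Gamma_k}V,\zeta(x_j)\rangle=-\langle\varepsilon,(L\zeta')(x_j)\rangle+\langle\varepsilon,(p-q(x_j)-\dot y_j)\zeta'(x_j)\rangle-\langle S,\zeta(x_j)\rangle.\tag{4.4}$$
By (2.1), the matrix on the left has a bounded inverse. Using only the $L^\infty$ bound on $\varepsilon$, we get $m_j=o(1)$. Hence $\dot y_j=o(1)$.

**Step 1: $N$ is bounded.** We use the Martel–Merle monotonicity argument. Let $\psi(x)=(1+e^{-x/4})^{-1}$, so that $|\psi'''|\le\psi'/16$. Fix $t_0\le t_*$ and $x_0>0$. Apply (2.3) for $t\le t_0$ with the weight $\psi$ and
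$$\xi(t)=y_1(t_0)+x_0+\tfrac12(t_0-t).$$

For a large constant $C_0$, the function $|U|$ is small on $x\ge y_1(t)+C_0$, so the total integrand in (2.3) is nonpositive there. On $x\le y_1(t)+C_0$ we have $\psi'(x-\xi)\lesssim e^{-x_0/4-(t_0-t)/16}$. Also $\int U^2\psi(x-\xi)\to0$ as $t\to-\infty$. Integrating in time gives
$$\int_{x>y_1(t_0)+x_0}U(t_0)^2\lesssim e^{-x_0/4}.$$
Since $2a<1/4$, it follows that $N\lesssim1$ and that $e^{ax}\varepsilon$ is continuous in time with values in $L^2$.

**Step 2: the modulation terms.** Let $\lambda_1=1$ and $\lambda_2=e^{-ay}$, so that $e^{ax_1}=\lambda_je^{ax_j}$. For any $r$ and $\zeta$,
$$\lambda_j|\langle r,\zeta(x_j)\rangle|\le\|r\|_a\|e^{-ax}\zeta\|.$$
Multiply (4.4) by $\lambda_j$ and regard it as a system for the unknowns $\lambda_km_k$. Its coefficients are $\langle e^{ax_k}\nabla_{\Gamma_k}V,e^{-ax_j}\zeta(x_j)\rangle$. By (3.1),
$$e^{ax_k}\nabla_{\Gamma_k}V=(e^{ax}\Lambda,-e^{ax}Q')(x_k)+o(1)\quad\text{in }L^2.$$
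So the blocks with $j\ne k$ are $o(1)$. The diagonal blocks are within $O(\eta)+o(1)$ of the invertible triangular matrix given by (2.1).

On the right side of (4.4), we have $LQ'=0$, and $LZ'=-Q$ is orthogonal to $\varepsilon$ after translation. So, after multiplication by $\lambda_j$, the first term is $O(\eta N)$. The second is $o(1)N$ and the third is $O(\rho)$. Therefore
$$\sum_k\lambda_k|m_k|+\Big\|S+\sum_km_k\cdot\nabla_{\Gamma_k}V\Big\|_a\le(C\eta+o(1))N+C\rho,\tag{4.5}$$
with $C$ independent of $\eta$.

**Step 3: contraction over a fixed time.** Consider an interval $[t_0,t_0+\tau]\subset(-\infty,t_*]$. For $0\le t\le\tau$ set
$$\phi(t)=e^{a(x-y_1(t_0))}\varepsilon(t_0+t),\qquad\phi_0=\phi(0),\qquad q_j=q(\cdot-y_j(t_0)).$$
On this interval each $y_j$ moves by $o(1)$. So (4.3) and (4.5) give
$$\phi_t=\mathcal A_0\phi-D(p\phi)+\mathcal F,\qquad\|\mathcal F\|\le(C\eta+o(1))\|\phi\|+C\rho(t_0),\tag{4.6}$$
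with $p=q_1+q_2+o(1)$ in $L^\infty$. By (2.5) and the singular Gronwall inequality, $\|\phi(t)\|\le C_\tau(\|\phi_0\|+\rho(t_0))$.

Let $T_j=T_0+K_j$ be the semigroup $T$ translated to $y_j(t_0)$. We compare $\phi$ with
$$\Psi(t)=\big(T_1(t)+T_2(t)-T_0(t)\big)\phi_0.$$
By (4.1), Lemma 3 and (2.5), after decreasing $\gamma$ if necessary,
$$\|\Psi(\tau)\|\le C\big(e^{-\gamma\tau}+(1+\tau)\eta\big)\|\phi_0\|.$$
Moreover $\Psi(0)=\phi_0$ and
$$\Psi_t=\mathcal A_0\Psi-D((q_1+q_2)\Psi)+D\big(q_1K_2(t)\phi_0+q_2K_1(t)\phi_0\big).$$

Multiplication by $q(\cdot\pm y)$ tends strongly to $0$ as $y\to\infty$, and $K(t)$ is compact. Hence $\|q_1K_2(t)\|+\|q_2K_1(t)\|\to0$ for each $t$. By dominated convergence this also holds in $L^3(0,\tau)$.

Since $t^{-1/2}\in L^{3/2}(0,\tau)$, Duhamel's formula, (2.5) and Gronwall's inequality give
$$\|\phi(\tau)-\Psi(\tau)\|\le C_\tau\big((\eta+o(1))\|\phi_0\|+\rho(t_0)\big).$$
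Choose $\tau$ large, then $\eta$ small, then $h$ small. We obtain
$$N(t_0+\tau)\le\tfrac12N(t_0)+C\rho(t_0).$$
Since $\dot y=o(1)$, we have $\rho(t-\tau)\le\frac32\rho(t)$. Iterating backward in time and using Step 1 gives $N\lesssim\rho$. The bound on $m_j$ now follows from (4.5).

**Step 4: derivatives.** Suppose $\phi_t-\mathcal A_0\phi=G$ with zero initial data. The Fourier transform gives
$$\|\phi\|_{L^\infty_tH^k}+\|\phi\|_{L^2_tH^{k+1}}\lesssim\|G\|_{L^2_tH^{k-1}}.$$
Multiplication by $p$ is uniformly bounded on $L^2$ and on $H^1$, because $\|p\|_{L^\infty}+\|p_x\|\lesssim1$. Apply this estimate to time cutoffs of (4.6) on $[t-3,t]$, first with $k=0$ and then with $k=1$. This proves (4.2). ∎

## 5. Global dynamics

Put $\delta=h^{4/5}$ and define rescaled variables by
$$\theta=ht,\qquad v=\frac\nu{2h},\qquad e^{-Y}=\frac{\alpha e^{-y}}{h^2}.$$

**Proposition 6.** *For small $h$, the solution is global, and (B) and (4.2) hold on $\mathbb R$. Moreover,*
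$$\int_{\mathbb R}e^{-Y/2}d\theta\lesssim1,\qquad\int_{\mathbb R}v^2e^{-2Y}d\theta=\frac4{15}+O(\delta).\tag{5.1}$$
*The limits $\mu_j^+=\lim_{t\to+\infty}\mu_j$ and $\lim_{t\to+\infty}(y_j-\mu_j^+t)$ exist, with $\mu_1^+=h+O(h\delta)$ and $\mu_2^+=-h+O(h\delta)$.*

*Proof.* Assume (B) on $(-\infty,t_*]$. Propositions 4 and 5 give
$$\dot\mu_j=\alpha_je^{-y}+O(he^{-9y/10}),\qquad\dot y_j=\mu_j+O(h^2e^{-9y/10}).\tag{5.2}$$
In the rescaled variables,
$$\frac{dv}{d\theta}=e^{-Y}+O(\delta e^{-9Y/10}),\qquad\frac{dY}{d\theta}=2v+O(\delta e^{-9Y/10}).\tag{5.3}$$
Also $|v^2+e^{-Y}-1|\le\frac12$ by (B), and $(v,Y)\to(-1,\infty)$ as $\theta\to-\infty$.

Where $|v|\le\frac12$, we have $e^{-Y}\ge\frac14$, hence $dv/d\theta\ge\frac15$. So the set $\{|v|\le\frac12\}$ is an interval of length at most $5$, possibly empty. Before it $dY/d\theta\le-\frac12$, and after it $dY/d\theta\ge\frac12$. Since $e^{-Y}\le\frac32$, we get $\int e^{-Y/2}d\theta\lesssim1$, uniformly in $t_*$.

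Integrating the derivatives of $v^2+e^{-Y}$ and of $\mu_1+\mu_2$ from $-\infty$ now gives
$$v^2+e^{-Y}=1+O(\delta),\qquad\mu_1+\mu_2=O(h\delta).\tag{5.4}$$
This strictly improves the first two bounds in (B).

For the third bound let $R=R_1+R_2$. By conservation, $\|U\|^2-\|R\|^2=O(h)$ and $E(U)-E(R)=O(h)$. The products of $w$ with $R$, $R_{xx}$ and $f(R)$ are $O(\|W\|_{L^\infty}+e^{ay}N)=O(h)$. Expanding the mass gives $\|w\|^2\lesssim h$. Expanding the energy then gives $\|w_x\|^2\lesssim h+\|w\|^2\lesssim h$.

All bounds in (B) are thus strictly improved. By continuity and the local Cauchy theory, the solution is global and (B) holds on $\mathbb R$.

The argument above also shows that $Y$ grows linearly as $\theta\to+\infty$. By (5.2) the stated limits exist, and by (5.4) we have $v(+\infty)=1+O(\delta)$. Finally, by (5.3) and (5.4),
$$\int v^2e^{-2Y}d\theta=\int v^2(1-v^2)\frac{dv}{d\theta}\,d\theta+O(\delta)=\int_{-1}^1v^2(1-v^2)\,dv+O(\delta)=\frac4{15}+O(\delta).\qquad∎$$

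## 6. Proof of Theorem 1

Let $\ell=|\ln h|$ and $s(t)=s(\Gamma(t))$. Since $y=2\ell+Y+\ln\alpha$, formula (3.3) becomes
$$s=\Delta\,h^3\ell\,ve^{-Y}+O\big(h^3(1+|Y|)e^{-Y}\big).$$
By (5.1),
$$\|s\|_{L^2(dt)}=\frac2{\sqrt{15}}|\Delta|h^{5/2}\ell+O(h^{5/2}),\qquad\int|s|^3dt\lesssim h^8\ell^3.\tag{6.1}$$

**The solution behind the solitons.** Let
$$\xi(t)=y_2-2y=y_1-3y,\qquad\Omega_t=[\xi(t),\xi(t)+1],\qquad\rho_1=e^{3ay}\rho=h^2e^{-4y/5}.$$
Then $\dot\xi=O(h)$, and (5.1) gives $\|\rho_1\|_{L^2(dt)}\lesssim h^{31/10}\le h^3$.

By (3.2) and the decay of the solitons, $\|V-s\|_{H^2(\Omega_t)}\lesssim e^{-(2-a)y}\lesssim\rho$. On $x\ge\xi$ we have $e^{-ax_1}\le e^{3ay}$. So (4.2) gives
$$\|U-s\|_{H^1(\Omega_t)}+\|\varepsilon\|_{H^1(x>\xi)}\lesssim\rho_1,\qquad\int_{\mathbb R}\|U-s\|_{H^2(\Omega_t)}^2dt\lesssim h^6.\tag{6.2}$$

**The fluxes.** With the cutoff $\chi$ of §3, put
$$\mathfrak m(t)=\int U^2\chi(x-\xi),\qquad\mathfrak e(t)=\int e(U)\chi(x-\xi).$$
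Both tend to $0$ as $t\to-\infty$. Insert $U=s+(U-s)$ in (2.3) and (2.4), and use $\int\chi'=-1$ and $\int\chi'''=0$. This gives
$$\dot{\mathfrak m}=s^2+O(hs^2+|s|\rho_1+\rho_1^2),\qquad|\dot{\mathfrak e}|\lesssim\|U-s\|_{H^2(\Omega_t)}^2+|s|^3.$$
So the limits $\mathfrak m^+$ and $\mathfrak e^+$ at $+\infty$ exist, and
$$\sqrt{\mathfrak m^+}=\|s\|_{L^2(dt)}+O(h^3),\qquad\mathfrak e^+=O(h^6).\tag{6.3}$$

**The defect.** Let $c_j^+=1+\mu_j^+$ and $x_j^+=\lim(y_j-\mu_j^+t)$. Then $w^+(t,\cdot+t)-w(t)\to0$ in $H^1$.

By (3.1) and (6.2), $w\to0$ in $H^1(x>\xi(t))$. Since $\xi(t)/t\to-5h+O(h\delta)$, this proves the convergence stated in the theorem. Also $R_1+R_2\to0$ in $H^1(x<\xi(t)+1)$. Therefore
$$\|w(t)\|^2\to\mathfrak m^+,\qquad E(w(t))\to\mathfrak e^+.$$
With (6.1) and (6.3), this proves the first part of (1.3).

Next, by the Gagliardo–Nirenberg inequality,
$$\|w_x\|^2\le2E(w)+C\|w\|^{5/2}\|w_x\|^{1/2}.$$
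Young's inequality gives $\limsup\|w_x\|^2\lesssim|\mathfrak e^+|+(\mathfrak m^+)^{5/3}\lesssim h^6$. This is the second part of (1.3).

**The speeds.** Let
$$d_1=M(c_1^+)-M(1+h),\qquad d_2=M(c_2^+)-M(1-h).$$
As $t\to+\infty$, the two solitons and $w$ decouple. Conservation of mass gives $d_1+d_2=-\mathfrak m^+$.

We have $\partial_cE(Q_c)=-\frac c2M'(c)$. So conservation of energy and Cauchy's mean value theorem give $\bar c_1d_1+\bar c_2d_2=2\mathfrak e^+$, where $\bar c_1=1+h+O(h\delta)$ and $\bar c_2=1-h+O(h\delta)$. Solving,
$$d_1=\frac{\bar c_2\mathfrak m^++2\mathfrak e^+}{\bar c_1-\bar c_2},\qquad-d_2=\frac{\bar c_1\mathfrak m^++2\mathfrak e^+}{\bar c_1-\bar c_2}.$$
By (6.1) and (6.3), both quantities equal
$$\frac{\mathfrak m^+}{2h}(1+O(\delta))+O(h^5)=\frac2{15}\Delta^2h^4\ell^2+O(h^4\ell).$$
Dividing by $M'(1)+O(h)$ gives (1.4). ∎

## 7. Proof of Theorem 2

Recall that $g(u)=2F(u)/u^2$ and $(Q_c')^2=Q_c^2(c-g(Q_c))$. For $c<c_*$ we have $g'>0$ on $(0,Q_c(0)]$ [MM1, Claim 2.2]. Let $\sigma=g^{-1}$, so that $\sigma(c)=Q_c(0)$. Introduce the Abel transform
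$$\mathcal T\phi(c)=2\int_0^c\frac{\phi(\gamma)}{\sqrt{c-\gamma}}\,d\gamma.$$
It is injective, since $\mathcal T^2\phi(c)=4\pi\int_0^c\phi$.

The change of variable $\gamma=g(Q_c(x))$ gives $I=\mathcal T\sigma'$ and $M=\mathcal T(\sigma\sigma')$. Fubini's theorem and an integration by parts give
$$\int_0^cI=\mathcal T\sigma,\qquad cI=\mathcal T(\gamma\sigma')+\tfrac12\mathcal T\sigma.$$
Hence
$$bM(c)-6cI(c)+6\int_0^cI=\mathcal T\big(b\sigma\sigma'-6\gamma\sigma'+3\sigma\big)(c).\tag{7.1}$$

The derivative of the left side is $\Delta(c)$. Near $0$ we have $\sigma+\gamma\sigma'=O(\gamma^{1/(n-1)})$, and $b\ne0$ only when $n=2$. So the argument of $\mathcal T$ in (7.1) is bounded near $0$, and both sides tend to $0$ as $c\to0$.

It follows that $\Delta\equiv0$ on $(0,c_0)$ if and only if $b\sigma\sigma'-6\gamma\sigma'+3\sigma=0$ there. In terms of $g$, this condition is
$$3ug'(u)-6g(u)+bu=0\qquad\text{on }(0,\sigma(c_0)).$$
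Its solutions are $g=\frac b3u+Cu^2$, that is, $f=\frac b2u^2+2Cu^3$. This proves the first assertion. It also checks formula (3.3) independently, since the coefficient vanishes in exactly the integrable cases.

Now let $f$ be real analytic. Then $\sigma$ is analytic on $(0,c_*)$, and
$$I(c)=2\sigma\int_0^1\frac{d\tau}{\sqrt{g(\sigma)-g(\tau\sigma)}},\qquad M(c)=2\sigma^2\int_0^1\frac{\tau\,d\tau}{\sqrt{g(\sigma)-g(\tau\sigma)}}.$$
The quotient $(g(\sigma)-g(\tau\sigma))/(1-\tau)$ is analytic and positive for $\tau\in[0,1]$. So $I$, $M$ and $\Delta$ are analytic on $(0,c_*)$.

If $f$ is not a polynomial of degree at most $3$, the first assertion shows that $\Delta\not\equiv0$, so its zeros are isolated. At any other $c$ with $M'(c)>0$, the limit in (1.3) is positive for small $h$, and the collision is inelastic. ∎

## References

[EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

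[H] J. Holmer, Dynamics of KdV solitons in the presence of a slowly varying potential, arXiv:1001.1583.

[K] T. Kato, On the Cauchy problem for the (generalized) Korteweg–de Vries equation, *Adv. Math. Suppl. Stud.* 8 (1983).

[KPV] C. Kenig, G. Ponce, L. Vega, Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle, *Comm. Pure Appl. Math.* 46 (1993).

[Ma] Y. Martel, Asymptotic N-soliton-like solutions of the subcritical and critical generalized Korteweg–de Vries equations, *Amer. J. Math.* 127 (2005).

[MM1] Y. Martel, F. Merle, Asymptotic stability of solitons of the gKdV equations with general nonlinearity, *Math. Ann.* 341 (2008); arXiv:0706.1174.

[MM2] Y. Martel, F. Merle, Stability of two soliton collision for nonintegrable gKdV equations, *Comm. Math. Phys.* 286 (2009); arXiv:0709.2677.

[MM3] Y. Martel, F. Merle, Description of two soliton collision for the quartic gKdV equation, *Ann. of Math.* 174 (2011).

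[MM4] Y. Martel, F. Merle, Inelastic interaction of nearly equal solitons for the quartic gKdV equation, *Invent. Math.* 183 (2011); arXiv:0910.3204.

[MM5] Y. Martel, F. Merle, On the nonexistence of pure multi-solitons for the quartic gKdV equation, arXiv:1409.7876.

[Mi] T. Mizumachi, Weak interaction between solitary waves of the generalized KdV equations, *SIAM J. Math. Anal.* 35 (2003).

[Mu] C. Muñoz, On the inelastic 2-soliton collision for gKdV equations with general nonlinearity, *Int. Math. Res. Not.* (2010); arXiv:0903.1240.

[PV] D. Pilod, F. Valet, Dynamics of the collision of two nearly equal solitary waves for the Zakharov–Kuznetsov equation, arXiv:2403.02262.

[PW] R. Pego, M. Weinstein, Asymptotic stability of solitary waves, *Comm. Math. Phys.* 164 (1994).

[W] M. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, *Comm. Pure Appl. Math.* 39 (1986).

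Numbered statements from the Martel–Merle papers refer to the arXiv versions.
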